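\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Uniqueness of one-phase blow-ups outside codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Free boundary, variational solutions, non-isolated singularities, \L ojasiewicz inequality}
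\subjclass{35R35}

\begin{abstract}
We prove that a Lipschitz stationary solution of the one-phase problem in $\R^d$ has a unique blow-up at every free boundary point outside a set of Hausdorff dimension at most $d-4$. For $d\le3$ there are no exceptional points. Nothing is assumed about the blow-ups, which may be unstable, non-integrable, of multiplicity two, or singular away from the origin.

The proof rests on a slicing formula for the Weiss energy. It gives a \L ojasiewicz inequality with the optimal exponent at two-plane solutions. At cylindrical cones it gives a \L ojasiewicz inequality with an error term, which we absorb by averaging over the singular set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{one-phase problem} asks for a function $u:B_1\subset\R^d\to[0,\infty)$ such that
$$\Delta u=0\quad\text{in }\Omega_u:=\{u>0\},\qquad |\nabla u|=1\quad\text{on }\Gamma_u:=\partial\Omega_u\cap B_1.$$
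These are the Euler-Lagrange equations of the functional $\int|\nabla u|^2+|\Omega_u|$ of Alt and Caffarelli \cite{AC}; see \cite{FR} for a recent survey. Many solutions of interest do not minimize it. The \emph{variational solutions} of \cite{W03,KW} (Definition \ref{def:var}) are only required to be stationary under inner variations. They include minimizers, weak solutions, limits of classical solutions and limits of the singular perturbation problem of combustion theory.

Let $z_0\in\Gamma_u$. By the monotonicity formula of Weiss \cite{W98}, the rescalings $u_{z_0,r}(z):=r^{-1}u(z_0+rz)$ converge along subsequences $r\to0^+$ to $1$-homogeneous solutions, the \emph{blow-ups} of $u$ at $z_0$. A basic question is whether the limit depends on the subsequence.

It does not when one blow-up is smooth away from the origin. This was shown for minimizers in \cite{ESV}, and for weak solutions and cones that are integrable through rotations in \cite{ERZ}. Carducci and Velichkov \cite{CV} then proved it for all variational solutions and all such cones. The singular points covered by these theorems are isolated, so there are at most countably many of them.

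The singular set can be much larger. Let $\Theta(u,z_0)\in[\omega_d/2,\omega_d]$ be the Weiss density, where $\omega_d:=|B_1|$. The set
$$\Sigma^H_u:=\{z_0\in\Gamma_u:\ \Theta(u,z_0)=\omega_d\}$$
can have dimension $d-1$, as for the \emph{two-plane solutions} $\theta|z\cdot e|$, with $\theta>0$ and $|e|=1$. Kriventsov and Weiss \cite{KW} proved uniqueness at $\HH^{d-1}$-almost every point of $\Sigma^H_u$. The rest of the singular set can have dimension $d-3$, as for the product of the double cone of \cite{AC} with $\R^{d-3}$. The results above say nothing about its non-isolated points.

\subsection{Main results}

Our main theorem treats both parts of the singular set, with no hypothesis on the solution or on its blow-ups. Throughout the paper $d\ge2$.

\begin{theorem}[Uniqueness of the blow-up]\label{thm:main}
Let $u$ be a variational solution of the one-phase problem in $B_1\subset\R^d$. There is a set $\NN\subset\Gamma_u\setminus\Sigma_u^H$, with
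$$\NN=\emptyset\quad\text{if }d\le3,\qquad \dim_{\HH}\NN\le d-4\quad\text{if }d\ge4,$$
such that $u$ has a unique blow-up $b$ at every $z_0\in\Gamma_u\setminus\NN$. Moreover, one of the following holds, for some $C,\alpha>0$ depending on $u$ and $z_0$ and for all small $r$:
\begin{itemize}
\item[(i)] $z_0\in\Sigma^H_u$ and $b\equiv0$;
\item[(ii)] $z_0\in\Sigma^H_u$, $b$ is a two-plane solution and $\|u_{z_0,r}-b\|_{L^\infty(B_1)}\le Cr^\alpha$;
\item[(iii)] $z_0\notin\Sigma^H_u$, $b\not\equiv0$ and $\|u_{z_0,r}-b\|_{L^\infty(B_1)}\le C|\log r|^{-\alpha}$.
\end{itemize}
\end{theorem}

Thus the uniqueness problem is settled in $\R^3$, and in $\R^4$ it can fail only on a set of dimension zero. We do not prove uniqueness at every point when $d\ge4$. A single point of non-uniqueness in $\R^4$ would give, by adding variables, a $(d-4)$-dimensional set of such points in $\R^d$. So the bound $d-4$ cannot be lowered without solving the four-dimensional problem in full.

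Near two-plane points the estimate is uniform.

\begin{theorem}[Two-plane points]\label{thm:wedge}
Let $u$ be a variational solution in $B_1$, and suppose that one blow-up at $z_0\in\Gamma_u$ is a two-plane solution. Then there are $r_0,C,\alpha>0$ such that, for every $z\in\Sigma^H_u\cap B_{r_0}(z_0)$, there is a two-plane solution $b_z$ with
$$\|u_{z,r}-b_z\|_{L^\infty(B_1)}\le Cr^\alpha\quad\text{for every }r\in(0,r_0).$$
Moreover, $\Sigma^H_u\cap B_{r_0}(z_0)$ is contained in a $C^{1,\alpha}$ hypersurface.
\end{theorem}

We do not assume here that $\Omega_u$ splits into two phases near $z_0$. The two sides could be joined by many small necks, as in the periodic solutions of \cite{BSS}, whose blow-downs are two-plane solutions.

For the remaining singular points we obtain the following description.

\begin{corollary}[Structure of the singular set]\label{cor:structure}
Let $u$ be a variational solution in $B_1\subset\R^d$, with $d\ge4$. Up to a set of Hausdorff dimension at most $d-4$, the singular points in $\Gamma_u\setminus\Sigma^H_u$ are covered by countably many $C^1$ submanifolds of dimension $d-3$.
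\end{corollary}

By a result of Restrepo \cite{Res}, the Lipschitz assumption in the definition of variational solution can be replaced by H\"older continuity in these statements.

\subsection{Main ideas of the proof}

Let $W$ be the Weiss energy. Its derivative in the scale is a weighted $L^2$ norm of $h:=z\cdot\nabla u-u$. Uniqueness follows from an inequality $(W-\Theta)^q\le C\int h^2$ with $q<2$. For cones with isolated singularity this is the strategy of Simon \cite{S83}, carried out for the one-phase problem in \cite{CV}. It uses a Lyapunov-Schmidt reduction on the spherical section of the cone, which breaks down when the section is singular. Even for area-minimizing hypersurfaces, cylindrical cones have been treated at every point only for special cross-sections \cite{S94,Sz,Cyl}.

We start from an exact identity, Lemma \ref{lem:slice}. Write $z=(x,y)\in\R^n\times\R^{d-n}$. The identity expresses $W$ through spherical slices of $u$ that stay \emph{away from the axis} $\{x=0\}$, plus a quadratic form in $h$ and $\nabla_yu$. Hence the free boundary near the axis never has to be described. Applying the inequality of \cite{CV} on each slice gives the following.

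\begin{theorem}[\L ojasiewicz inequality at cylindrical cones]\label{thm:loj}
Let $3\le n\le d$ and $b(x,y)=b_0(x)$, where $b_0$ is a cone with isolated singularity in $\R^n$. There are $q\in[1,2)$ and $\delta,C>0$, depending only on $d$, $b_0$ and $L$, such that the following holds. If $u$ is a variational solution in $B_4$ with Lipschitz constant $L$ and $\|u-b\|_{L^\infty(B_4)}\le\delta$, then
$$|W(u)-W(b)|^q\le C\int_{B_4\setminus B_{1/2}}\big(h^2+|\nabla_yu|^2\big).$$
\end{theorem}

The error term $\nabla_yu$ is controlled by the energy drops at $d-n+1$ nearby points in general position. We take $n=3$. If uniqueness failed on a set of dimension larger than $d-4$, a Frostman measure on that set would supply such points at a definite fraction of the scales. We show that this fraction is enough to force the decay of the energy at almost every point.

Applying a \L ojasiewicz inequality on slices and averaging the energy drops over the singular set are ideas from Simon's work on rectifiability \cite{S95}, which concerns almost every point of the top stratum. The use of points in general position is also central in \cite{NV}, and in \cite{EE} for the one-phase problem. Our count of the scales is a variant of the local entropy averages of \cite{HS}.

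The averaging is too weak on $\Sigma^H_u$, where $n=1$. There we use instead that $|\nabla_yu|^2$ enters the slicing formula with a \emph{negative} sign near the axis. Since $W\ge\omega_d$, the necks cannot carry more energy than the distance from a two-plane solution allows. This replaces the ``no gaps'' hypothesis in the blow-up method of \cite{S93}, and it leads to a \L ojasiewicz inequality with $q=1$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the results that we need from \cite{KW,CV}. Section \ref{sec:slice} contains the slicing formula. We apply it to two-plane solutions in Section \ref{sec:wedge} and to cylindrical cones in Section \ref{sec:cyl}. The averaging argument is in Section \ref{sec:avg}, and Section \ref{sec:proofs} concludes the proofs.

\section{Variational solutions}\label{sec:prelim}

\subsection{Definition and monotonicity formula}

\begin{definition}\label{def:var}
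A variational solution in a ball $B$, with Lipschitz constant $L$, is an $L$-Lipschitz function $u:B\to[0,\infty)$ which is harmonic in $\Omega_u$ and satisfies
\begin{equation}\label{eq:stat}
\int\Big((|\nabla u|^2+\chi_{\Omega_u})\dive\xi-2\nabla u\cdot D\xi\,\nabla u\Big)=0
\end{equation}
for every $\xi\in C^1_c(B,\R^d)$. We call $u$ classical in an open set $U$ if $\Gamma_u\cap U$ is a smooth hypersurface with $\Omega_u$ on one side, $u$ is smooth up to it, and $|\nabla u|=1$ on it.
\end{definition}

By mollification, \eqref{eq:stat} holds for Lipschitz fields with compact support. The Laplacian $\Delta u$ is a non-negative measure supported in $\{u=0\}$, so
\begin{equation}\label{eq:outer}
\int\big(\psi|\nabla u|^2+u\nabla u\cdot\nabla\psi\big)=0\quad\text{for every }\psi\in C^1_c(B).
\end{equation}

The Weiss energy is
$$W(u):=\int_{B_1}\big(|\nabla u|^2+\chi_{\Omega_u}\big)-\int_{\partial B_1}u^2.$$
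We write $u_r:=u_{0,r}$, $W(z_0,r):=W(u_{z_0,r})$ and $\Theta(u,z_0):=\lim_{r\to0^+}W(z_0,r)$. We also set $h_{z_0}:=(z-z_0)\cdot\nabla u-u$ and $h:=h_0$. The monotonicity formula \cite{W98,KW} reads
\begin{equation}\label{eq:mono}
W(z_0,r_2)-W(z_0,r_1)=2\int_{B_{r_2}(z_0)\setminus B_{r_1}(z_0)}\frac{h_{z_0}^2}{|z-z_0|^{d+2}}.
\end{equation}
By the Cauchy-Schwarz inequality, it implies
\begin{equation}\label{eq:drift}
\|u_{z_0,r_2}-u_{z_0,r_1}\|^2_{L^2(\partial B_1)}\le\log(r_2/r_1)\,\big(W(z_0,r_2)-W(z_0,r_1)\big).
\end{equation}
Finally, by \eqref{eq:outer}, for almost every $r$ we have
\begin{equation}\label{eq:volume}
W(u_r)=r^{-d}|\Omega_u\cap B_r|+r^{-d-1}\int_{\partial B_r}uh.
\end{equation}

\subsection{Compactness and regularity}

\begin{proposition}\label{prop:kw}
Let $u$ and $u^j$ be variational solutions in a ball $B$ with Lipschitz constant $L$.
\begin{itemize}
\item[(i)] For $z_0\in\Gamma_u$ we have $\Theta(u,z_0)=\lim_{r\to0^+}r^{-d}|\Omega_u\cap B_r(z_0)|\in[\omega_d/2,\omega_d]$. The density is upper semicontinuous, so $\Sigma^H_u$ is closed in $B$.
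\item[(ii)] If the $u^j$ are uniformly bounded, a subsequence converges uniformly and in $H^1_{\rm loc}$ to a variational solution $u^\infty$. The functions $\chi_{\Omega_{u^j}}$ converge in $L^1_{\rm loc}$. If $u^\infty\equiv0$, their limit is the constant $0$ or $1$. Otherwise it is $\chi_{\Omega_{u^\infty}}$, and the free boundaries converge locally in the Hausdorff distance.
\item[(iii)] If one blow-up of $u$ at $z_0$ is a half-space solution $(z\cdot e)_+$, then $u$ is classical near $z_0$.
\item[(iv)] Suppose that $u^\infty\not\equiv0$ is classical in $U$, and let $U'\Subset U$. Then $u^j$ is classical in $U'$ for large $j$. In $U'$ the free boundaries converge smoothly, and so do the $u^j$ up to the free boundary.
\end{itemize}
\end{proposition}

Items (i) and (ii) are contained in \cite[Theorem 1.2, Lemma 3.3, Proposition 3.5, Lemma 8.1, Theorem 9.3]{KW}; see also \cite[Propositions 2.7 and 2.8]{CV}. Item (iii) is \cite[Lemma 2.10]{CV}. Item (iv) is the local argument that proves \cite[Lemma 6.2]{CV}. Namely, upper semicontinuity of the density excludes points of $\Sigma^H_{u^j}$ near $\overline{U'}$, so $u^j$ is a viscosity solution there by \cite[Lemma 8.3]{KW}. Then \cite{DS} and \cite{KN} apply.

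We note a consequence of (i) and (ii). If $0\in\Gamma_{u^j}$, $\overline B_1\subset B$ and $W(u^j)\le\Theta_1<\omega_d$, then $u^\infty\not\equiv0$. Indeed, otherwise $W(u^j)$ would tend to $0$ or to $\omega_d$.

\subsection{Cones}

A \emph{cone} is a $1$-homogeneous variational solution $b\not\equiv0$ in $\R^d$. It has \emph{isolated singularity} if it is classical in $\R^d\setminus\{0\}$. Its \emph{spine} $S(b)$ is the linear space of the vectors $z$ such that $b(\cdot+z)=b$. We have $W(b)=|\Omega_b\cap B_1|$. By \eqref{eq:mono}, every $z\in\Gamma_b$ satisfies $\Theta(b,z)\le W(b)$, with equality only if $z\in S(b)$. Every blow-up of $b$ at $z$ is invariant along $S(b)$ and along $z$.

\begin{lemma}\label{lem:cones}
Let $b$ be a cone in $\R^d$.
\begin{itemize}
\item[(i)] If $W(b)=\omega_d$, then $b$ is a two-plane solution.
\item[(ii)] If $W(b)<\omega_d$ and $\dim S(b)\ge d-2$, then $b$ is a half-space solution.
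\item[(iii)] If $d\ge3$, $W(b)<\omega_d$ and $\{0\}\times\R^{d-3}\subset S(b)$, then $b(x,y)=b_0(x)$ for a cone $b_0$ with isolated singularity in $\R^3$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), the set $\{b=0\}$ is Lebesgue null. So each of its points has density $\omega_d$, and $\{b=0\}=S(b)$. Let $m:=\dim S(b)^\perp$. On the unit sphere of $S(b)^\perp$, the function $b$ is a positive eigenfunction with eigenvalue $m-1$. This forces $m=1$. By \eqref{eq:stat}, the two slopes of $b$ are equal.

In case (ii), $b$ depends on two variables, and each component of its positivity set is a half-plane. There is only one component because $W(b)<\omega_d$. The slope is $1$ by \eqref{eq:stat}.

In case (iii), let $z=(x,y)\in\Gamma_b$ with $x\ne0$. A blow-up of $b$ at $z$ is a cone with energy less than $\omega_d$ and spine of dimension at least $d-2$. We conclude by (ii) and Proposition \ref{prop:kw} (iii).
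\end{proof}

\subsection{The spherical energy}

For $\phi\ge0$ on $\mathbb S^{n-1}$, let
$$\F(\phi):=\int_{\mathbb S^{n-1}}\big(|\nabla_S\phi|^2-(n-1)\phi^2\big)+\HH^{n-1}(\{\phi>0\}).$$
When $n=1$, this is the number of points of $\mathbb S^0$ at which $\phi>0$.

The next result is the \L ojasiewicz inequality \cite[Proposition 5.1]{CV}. We have combined it with the bound on the reduced gradient from \cite[Lemma 6.4 and proof of Lemma 6.3]{CV}.

\begin{proposition}\label{prop:cv}
Let $b_0$ be a cone with isolated singularity in $\R^n$. There are $q\in[1,2)$ and $\delta_0,C>0$ such that the following holds. Let $\phi\ge0$ be continuous on $\mathbb S^{n-1}$. Suppose that $D:=\{\phi>0\}$ is the perturbation of $\Omega_{b_0}\cap\mathbb S^{n-1}$ given by a normal graph of $C^{2,\alpha}$ norm at most $\delta_0$. Suppose also that $\phi\in C^2(\overline D)$, $\|\phi-b_0\|_{L^2(\mathbb S^{n-1})}\le\delta_0$ and $|\F(\phi)-\F(b_0)|\le1$. Then
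$$|\F(\phi)-\F(b_0)|^q\le C\int_D\big(\Delta_S\phi+(n-1)\phi\big)^2+C\int_{\partial D}\big(1-|\nabla_S\phi|^2\big)^2.$$
\end{proposition}

\section{A slicing formula for the Weiss energy}\label{sec:slice}

Fix $1\le n\le d$. We write $z=(x,y)\in\R^n\times\R^{d-n}$ and $\rho:=|x|$. We set
$$h^x:=x\cdot\nabla_xu-u=h-y\cdot\nabla_yu,\qquad \phi_{\rho,y}(e):=\rho^{-1}u(\rho e,y)\quad\text{for }e\in\mathbb S^{n-1}.$$

Fix $\Phi\in C_c^\infty((1,2))$ with $\Phi\ge0$ and $\int\Phi(t)t^{n-1}\,dt=1$. Let $g\ge0$ be a smooth function on $[0,\infty)$, constant near $0$ and vanishing on $[2,\infty)$. We also write $g(z)$ for $g(|z|)$. Define
\begin{equation}\label{eq:weights}
f(z):=\Phi(\rho)\int_0^\infty g\big(\sqrt{t^2+|y|^2}\big)\,t^{n-1}\,dt,\qquad G(z):=\int_0^1(g-f)(tx,y)\,t^{n-1}\,dt.
\end{equation}
Both functions are smooth and radial in $x$, so $G_\rho/\rho$ is bounded. For each $y$, the function $g-f$ has zero integral in $x$. Hence
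$$\operatorname{supp}G\subset\{\rho\le2,\ |y|\le2\}\subset B_3\qquad\text{and}\qquad nG+\rho G_\rho=g-f.$$

\begin{lemma}[Slicing formula]\label{lem:slice}
Let $u$ be a variational solution in $B_4$. Then
\begin{equation}\label{eq:slice}
\begin{aligned}
\int_0^2(-g'(r))\,r^d\,W(u_r)\,dr&=\iint f\,\F(\phi_{\rho,y})\,\rho^{n-1}\,d\rho\,dy\\
&\quad+\int\Big[\Big(\frac{2G_\rho}{\rho}+\frac f{\rho^2}\Big)(h^x)^2+2h^x\,\nabla_yG\cdot\nabla_yu+(f-2G)|\nabla_yu|^2\Big].
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For a weight $k$ that is radial in $x$, set
$$I(k):=\int\Big(k\,(|\nabla u|^2+\chi_{\Omega_u})+\frac{k_\rho}{\rho}u^2\Big).$$
Since $g_\rho/\rho=g'(|z|)/|z|$, the left-hand side of \eqref{eq:slice} is $I(g)$ by Fubini's theorem. We compute $I(g-f)$ and $I(f)$ separately.

Testing \eqref{eq:stat} with $\xi=(Gx,0)$, and then using \eqref{eq:outer} with $\psi=G$, we get
\begin{align*}
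\int(g-f)(|\nabla u|^2+\chi_{\Omega_u})&=2\int\big(G|\nabla_xu|^2+(x\cdot\nabla_xu)\,\nabla G\cdot\nabla u\big)\\
&=2\int\big(h^x\,\nabla G\cdot\nabla u-G|\nabla_yu|^2\big).
\end{align*}
Here $\nabla G\cdot\nabla u=\rho^{-1}G_\rho(h^x+u)+\nabla_yG\cdot\nabla_yu$. Moreover,
$$2\int\frac{G_\rho}{\rho}uh^x=\int\Big(\nabla_xG\cdot\nabla_x(u^2)-\frac{2G_\rho}{\rho}u^2\Big)=-\int\Big(G_{\rho\rho}+\frac{n+1}{\rho}G_\rho\Big)u^2=-\int\frac{(g-f)_\rho}{\rho}u^2.$$
Therefore
$$I(g-f)=2\int\Big(\frac{G_\rho}{\rho}(h^x)^2+h^x\,\nabla_yG\cdot\nabla_yu-G|\nabla_yu|^2\Big).$$

Next, write $\phi=\phi_{\rho,y}$. Then $h^x=\rho^2\partial_\rho\phi$ and
$$|\nabla_xu|^2=|\nabla_S\phi|^2+\phi^2+\rho\,\partial_\rho(\phi^2)+\rho^{-2}(h^x)^2.$$
An integration by parts in $\rho$ gives
$$\int\big(f\phi^2+\rho\,\partial_\rho(f\phi^2)\big)\rho^{n-1}\,d\rho=-(n-1)\int f\phi^2\rho^{n-1}\,d\rho.$$
It follows that
$$I(f)=\iint f\,\F(\phi_{\rho,y})\,\rho^{n-1}\,d\rho\,dy+\int f\big(\rho^{-2}(h^x)^2+|\nabla_yu|^2\big).$$
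Adding the expressions for $I(g-f)$ and $I(f)$ proves \eqref{eq:slice}.
\end{proof}

\section{\L ojasiewicz inequality at two-plane solutions}\label{sec:wedge}

This section is devoted to the following estimate.

\begin{proposition}\label{prop:wedge}
Given $\theta_0>0$, there are $\delta,C>0$ depending only on $d$, $L$ and $\theta_0$ such that the following holds. Let $u$ be a variational solution in $B_4$ with Lipschitz constant $L$ and $0\in\Sigma^H_u$. Suppose that, for some unit vector $e$,
\begin{equation}\label{eq:wedge-hyp}
\big\|u-\theta_0|z\cdot e|\big\|_{L^2(\partial B_1)}\le\delta\qquad\text{and}\qquad W(u_4)-\omega_d\le\delta.
\end{equation}
Then
$$W(u)-\omega_d\le C\int_{B_4}h^2.$$
\end{proposition}

\begin{proof}
Suppose not. Then there are solutions $u^j$ satisfying \eqref{eq:wedge-hyp} with $\delta_j\to0$, and such that
\begin{equation}\label{eq:contra}
W(u^j)-\omega_d>j\eta_j^2,\qquad\text{where }\eta_j:=\|z\cdot\nabla u^j-u^j\|_{L^2(B_4)}.
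\end{equation}
By \eqref{eq:mono} we have $\eta_j\to0$. So, up to rotations, $u^j$ converges to a two-plane solution of slope $\theta_0$, uniformly and in $H^1_{\rm loc}(B_4)$. Let
$$\eps_j:=\min_{a\in\R^d}\big\|u^j-|a\cdot z|\big\|_{L^2(B_4)}.$$
We choose coordinates $z=(x,y)\in\R\times\R^{d-1}$ in which the minimum is attained by $\theta_j|x|$. Then $\theta_j\to\theta_0$. We drop the index $j$ and set
$$w:=u-\theta|x|,\qquad\sigma:=\operatorname{sign}x,\qquad\mu:=\Delta u,\qquad Z:=\{u=0\}.$$
We will use the following facts.
\begin{itemize}
\item $\|w\|_{L^2(B_4)}=\eps$, and $w\to0$ uniformly and in $H^1_{\rm loc}(B_4)$.
\item For each $s>0$, the set $Z$ lies in $\{|x|<s\}$ when $j$ is large.
\item $\Delta w=\mu-2\theta\,\HH^{d-1}|_{\{x=0\}}$, and $w=-\theta|x|$ on the support of $\mu$.
\item $\nabla_yw=\nabla_yu$, $h^x=xw_x-w$ and $h=z\cdot\nabla w-w$.
\end{itemize}

\step{1} We prove the weighted Caccioppoli inequality
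\begin{equation}\label{eq:cacc}
\int_{B_3}x^2|\nabla w|^2\le C\eps^2.
\end{equation}
Take $\psi\in C_c^\infty(B_4)$ with $\psi=1$ in $B_3$. Testing the equation for $w$ with $x^2\psi^2w$ gives
$$\int x^2\psi^2|\nabla w|^2\le C\eps^2+2\theta\int|x|^3\psi^2\,d\mu.$$
The negative part $w_-$ vanishes on $\{x=0\}$, because $w=u\ge0$ there. Testing with $\psi^2w_-^3$ and using that $w$ and $\nabla w$ are bounded, we get
$$\theta^3\int|x|^3\psi^2\,d\mu=-\int\nabla w\cdot\nabla(\psi^2w_-^3)\le C\eps^2.$$
This proves \eqref{eq:cacc}. In particular, $\|h^x\|_{L^2(B_3)}\le C\eps$.

\step{2} We prove that
\begin{equation}\label{eq:tilt}
W(u)-\omega_d+\int_{B_1}|\nabla_yu|^2\le C\eps^2.
\end{equation}
Apply Lemma \ref{lem:slice} with $n=1$ and a non-increasing $g$ such that $g=1$ on $[0,1]$. Since $u>0$ on the support of $f$, the first term on the right of \eqref{eq:slice} equals $\int g\,dz=\omega_d\int(-g')r^d\,dr$. We move it to the left. By monotonicity, the left-hand side is then at least $c\,(W(u)-\omega_d)$, and this quantity is non-negative.

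By Step 1, the region $\{|x|\ge1\}$ contributes $O(\eps^2)$ to the last integral in \eqref{eq:slice}. In $\{|x|<1\}$ we have $f=0$, and $G$ coincides with $\int_0^1g(tx,y)\,dt$. The latter function is non-negative in $\R^d$ with bounded second derivatives, so $|\nabla G|^2\le CG$ in $\{|x|<1\}$. There the integrand is thus at most $C(h^x)^2-G|\nabla_yu|^2$. Since $G=1$ in $B_1$, we obtain \eqref{eq:tilt}.

By \eqref{eq:contra} and \eqref{eq:tilt}, we have $\eps>0$ and $\eta=o(\eps)$. Moreover, \eqref{eq:volume} and $W(u_r)\ge\omega_d$ give $|Z\cap B_1|\le C\int_{\partial B_r}u|h|$ for almost every $r\in(1,2)$. Integrating in $r$, we find
\begin{equation}\label{eq:zero}
|Z\cap B_1|\le C\eta=o(\eps).
\end{equation}

\step{3} We show that $w^2$ does not concentrate on $\{x=0\}$. More precisely,
\begin{equation}\label{eq:trace}
\int_{|y|<1/4}w(t,y)^2\,dy\le C\eps^2\quad\text{for every }|t|\le1/8.
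\end{equation}
For a Lipschitz function $\lambda$ with compact support in $B_1$, \eqref{eq:stat} with $\xi=(\lambda,0)$ reads
\begin{equation}\label{eq:normal}
\int\Big((|\nabla_yu|^2+\chi_{\Omega_u}-u_x^2)\lambda_x-2u_x\nabla_y\lambda\cdot\nabla_yu\Big)=0.
\end{equation}
Substituting $u_x=\theta\sigma+w_x$ and using $\int\lambda_x=0$, we obtain
\begin{equation}\label{eq:normal2}
\int(w_x^2+\chi_Z)\lambda_x=-2\theta\int\sigma\nabla w\cdot\nabla\lambda+\int|\nabla_yu|^2\lambda_x-2\int w_x\nabla_y\lambda\cdot\nabla_yu.
\end{equation}

By symmetry we may assume $t\ge0$. Let $\zeta:=\beta(x)\psi(y)$, where $\beta$ and $\psi$ are non-negative smooth cutoffs, equal to $1$ up to radius $1/4$ and supported within radius $1/2$. We take $\lambda:=x(x-t)_+\zeta$ in \eqref{eq:normal2}.

This function vanishes on $\{x\le0\}$, so the first term on the right equals $2\theta\int\lambda\,d\mu$. Since $|\nabla_y\lambda|\le C|x|$, the other two terms are $O(\eps^2)$ by \eqref{eq:cacc} and \eqref{eq:tilt}. On the left, the term containing $\beta'$ is $O(\eps^2)$, by \eqref{eq:cacc} and because $Z$ does not meet its support. Finally, $\partial_x\big(x(x-t)_+\big)\ge2(x-t)_+$. Altogether,
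\begin{equation}\label{eq:trace1}
2\int(x-t)_+\zeta\,w_x^2\le2\theta\int x(x-t)_+\zeta\,d\mu+C\eps^2.
\end{equation}

On the other hand, we test $\Delta(w^2)=2|\nabla w|^2+2w\Delta w$ with $(x-t)_+\zeta$. The Laplacian of this test function is $\psi\,\HH^{d-1}|_{\{x=t\}}$ plus a bounded function. Hence
$$\int\psi(y)\,w(t,y)^2\,dy\le2\int(x-t)_+\zeta\,|\nabla w|^2-2\theta\int x(x-t)_+\zeta\,d\mu+C\eps^2.$$
By \eqref{eq:trace1} and \eqref{eq:tilt}, the right-hand side is at most $C\eps^2$. This proves \eqref{eq:trace}.

\step{4} We pass to the limit in $w/\eps$. These functions are bounded in $L^2(B_4)$, and they are harmonic outside any fixed neighborhood of $\{x=0\}$ for large $j$. By \eqref{eq:trace}, a subsequence converges strongly in $L^2(B_{1/4})$. For $s\in(0,1)$ and almost every $z\in B_4$,
$$w(z)=s^{-1}w(sz)+\int_s^1\tau^{-2}h(\tau z)\,d\tau.$$
Since $\eta=o(\eps)$, the convergence is therefore strong in $L^2(B_4)$, and the limit $v$ is $1$-homogeneous.

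\step{5} We claim that $\sigma v$ is harmonic in $B_{1/2}$. Let $\psi\in C_c^\infty(B_1)$ be such that $\psi_x=0$ in a neighborhood of $\{x=0\}$.

First take $\lambda=\psi$ in \eqref{eq:normal2}. The left-hand side and the second term on the right are $O(\eps^2)$. The last term is at most $C\eps\|w_x\|_{L^2(B_1)}=o(\eps)$. We integrate the remaining term by parts in each half-space, divide by $\eps$ and let $j\to\infty$. This gives
\begin{equation}\label{eq:trans1}
\int\sigma v\,\Delta\psi=0.
\end{equation}

Next take $\lambda=x\psi$ in \eqref{eq:normal}, and add \eqref{eq:outer}. The terms $\psi u_x^2$ cancel, and we obtain
$$\int_Z(x\psi)_x=\int\Big((2\psi+x\psi_x)|\nabla_yu|^2-\psi_xu_xh^x+(u-2xu_x)\nabla_y\psi\cdot\nabla_yu\Big).$$
We have $u-2xu_x=-\theta|x|+w-2xw_x$. By \eqref{eq:cacc} and \eqref{eq:tilt}, the right-hand side equals
$$-\theta\int\big(|x|\nabla\psi\cdot\nabla w-\sigma\psi_xw\big)+O(\eps^2)=\theta\int\sigma w\,\Delta(x\psi)+O(\eps^2).$$
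The left-hand side is $o(\eps)$ by \eqref{eq:zero}. Hence
\begin{equation}\label{eq:trans2}
\int\sigma v\,\Delta(x\psi)=0.
\end{equation}

Now let $\varphi\in C_c^\infty(B_{1/2})$ be arbitrary. For small $s>0$, set $\beta_s(x):=\beta(x/s)$ and write
$$\varphi=\big[\beta_s\varphi(0,y)+(1-\beta_s)\varphi\big]+x\big[\beta_s\varphi_x(0,y)\big]+\beta_s\big(\varphi-\varphi(0,y)-x\varphi_x(0,y)\big).$$
We can apply \eqref{eq:trans1} to the first bracket and \eqref{eq:trans2} to the second. The Laplacian of the last term is bounded uniformly in $s$ and supported in $\{|x|\le s\}$. Letting $s\to0^+$ gives $\int\sigma v\,\Delta\varphi=0$, as claimed.

\step{6} Being harmonic and $1$-homogeneous, $\sigma v$ is linear, say $\sigma v=a\cdot z$. The function $|\theta x+\eps a\cdot z|-\theta|x|-\eps v$ is $O(\eps)$ in $B_4$, and it vanishes outside $\{|x|\le C\eps\}$. Therefore
$$\big\|u-|\theta x+\eps a\cdot z|\big\|_{L^2(B_4)}\le\|w-\eps v\|_{L^2(B_4)}+C\eps^{3/2}=o(\eps).$$
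This contradicts the definition of $\eps$.
\end{proof}

\section{\L ojasiewicz inequality at cylindrical cones}\label{sec:cyl}

We prove Theorem \ref{thm:loj}, and then a version of it that does not refer to a given cone.

\begin{proof}[Proof of Theorem \ref{thm:loj}]
Let $A:=B_4\setminus B_{1/2}$ and $\mathcal D:=\int_A(h^2+|\nabla_yu|^2)$. Note that $\mathcal D$ is bounded in terms of $d$, $b_0$ and $L$.

\step{1} We estimate the energy of the slices. Let $U:=\{1/2<\rho<5/2,\ |y|<5/2\}\subset A$. The cone $b$ is classical near $\overline U$. By Proposition \ref{prop:kw} (iv), if $\delta$ is small, $u$ is classical in $U$ and as close to $b$ as we wish in any $C^m$ norm. In particular, $\phi:=\phi_{\rho,y}$ satisfies the hypotheses of Proposition \ref{prop:cv} whenever $\rho\in[1,2]$ and $|y|\le2$.

Let $\nu$ be the outer normal to $\Omega_u$. Differentiating $|\nabla u|=1$ along $\Gamma_u$ gives $D^2u\,\nu=u_{\nu\nu}\nu$. So each of the functions $h$ and $\partial_{y_i}u$ solves
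$$\Delta v=0\quad\text{in }\Omega_u\cap U,\qquad\partial_\nu v=-u_{\nu\nu}v\quad\text{on }\Gamma_u\cap U.$$
The boundary and the coefficient $u_{\nu\nu}$ are uniformly smooth. Thus local estimates for the Robin problem bound the $C^1$ norms of these functions, on $\overline\Omega_u\cap\{1\le\rho\le2,\ |y|\le2\}$, by $C\mathcal D^{1/2}$. The same bound holds for $h^x=h-y\cdot\nabla_yu$.

In polar coordinates in $x$, the equations for $u$ become
\begin{align*}
\Delta_S\phi+(n-1)\phi&=-\partial_\rho h^x-(n-1)\rho^{-1}h^x-\rho\,\Delta_yu&&\text{in }\{\phi>0\},\\
1-|\nabla_S\phi|^2&=\rho^{-2}(h^x)^2+|\nabla_yu|^2&&\text{on }\partial\{\phi>0\}.
\end{align*}
Both right-hand sides are bounded by $C\mathcal D^{1/2}$. Proposition \ref{prop:cv} then gives
\begin{equation}\label{eq:slices}
|\F(\phi_{\rho,y})-\F(b_0)|\le C\mathcal D^{1/q}\quad\text{for }\rho\in[1,2],\ |y|\le2.
\end{equation}

\step{2} We apply Lemma \ref{lem:slice} with a non-zero $g\in C_c^\infty((1,2))$, $g\ge0$. By \eqref{eq:weights}, both $f$ and $G$ vanish in $B_1$. So the last integral in \eqref{eq:slice} is $O(\mathcal D)$ for $u$, while it vanishes for $b$. Subtracting the two formulas and using \eqref{eq:slices}, we get
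$$\Big|\int_1^2(-g')\,r^d\,\big(W(u_r)-W(b)\big)\,dr\Big|\le C\mathcal D^{1/q}+C\mathcal D.$$
By \eqref{eq:mono}, $|W(u_r)-W(u)|\le C\mathcal D$ for $r\in[1,2]$. Since $\int(-g')r^d\,dr=d\int g\,r^{d-1}\,dr>0$, the theorem follows.
\end{proof}

For a linear subspace $V$, we denote by $\nabla_Vu$ the projection of $\nabla u$ on $V$.

\begin{proposition}\label{prop:uniform}
Let $d\ge3$ and $\Theta_1\in(\omega_d/2,\omega_d)$. There are a finite set $\TT\subset\R$ and constants $q\in[1,2)$ and $\delta,C>0$, depending only on $d$, $L$ and $\Theta_1$, such that the following holds. Let $u$ be a variational solution in $B_5$ with Lipschitz constant $L$, such that
$$0\in\Gamma_u,\qquad W(u_5)\le\Theta_1,\qquad W(u_5)-\Theta(u,0)\le\delta.$$
Then, for every subspace $V$ of dimension $d-3$,
$$\dist(W(u),\TT)^q\le C\int_{B_4\setminus B_{1/2}}\big(h^2+|\nabla_Vu|^2\big).$$
\end{proposition}

\begin{proof}
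We may assume that $V=\{0\}\times\R^{d-3}$. Let $\mathcal K$ be the family of the $L$-Lipschitz cones $b$ with $V\subset S(b)$ and $W(b)\le\Theta_1$. It is compact in $L^\infty(B_4)$, by Proposition \ref{prop:kw} and the remark after it. By Lemma \ref{lem:cones} (iii), Theorem \ref{thm:loj} applies with $n=3$ to each $b\in\mathcal K$, with some constants $\delta_b$ and $q_b$.

We cover $\mathcal K$ by finitely many open balls of $L^\infty(B_4)$, with centers $b_i\in\mathcal K$ and radii $\delta_{b_i}$. We set $\TT:=\{W(b_i)\}_i$ and $q:=\max_iq_{b_i}$. Since $W(u)\in[\omega_d/2,\omega_d]$, the conclusion holds if $u$ lies in one of these balls. It also holds if the integral on the right is at least $\delta$.

It remains to show that one of these two cases occurs when $\delta$ is small. Otherwise there is a sequence of solutions outside the balls, with $\delta\to0$ and with the integral tending to zero. A subsequence converges to a non-zero solution. This limit is $1$-homogeneous by \eqref{eq:mono}. It is invariant along $V$ in an annulus, hence everywhere. So it belongs to $\mathcal K$, which is a contradiction.
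\end{proof}

\section{Averaging over the singular set}\label{sec:avg}

We now remove the error term $\nabla_Vu$ outside a set of dimension $d-4$.

\begin{proposition}\label{prop:avg}
Let $d\ge4$ and let $u$ be a variational solution in $B_1$. Let $\NN$ be the set of the points $z\in\Gamma_u\setminus\Sigma^H_u$ for which there is no $\alpha>0$ such that
\begin{equation}\label{eq:decay}
W(z,r)-\Theta(u,z)=O\big(|\log r|^{-1-\alpha}\big)\quad\text{as }r\to0^+.
\end{equation}
Then $\dim_\HH\NN\le d-4$.
\end{proposition}

\begin{proof}
Set $k:=d-3$. Suppose by contradiction that $\dim_\HH\NN>s>s'>k-1$.

\step{1} We choose a measure on $\NN$. The set $\NN$ is Borel. By Frostman's lemma \cite[Theorem 8.8]{Mat}, there is a probability measure $\mu$, supported in a compact set $K\subset\NN$, with
\begin{equation}\label{eq:frostman}
\mu(B_r(z))\le Cr^s\quad\text{for all }z\text{ and }r.
\end{equation}
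This bound survives if we restrict $\mu$ to a compact subset of positive measure and normalize. By Egorov's theorem, we may therefore assume that $\sup_K\Theta(u,\cdot)<\Theta_1<\omega_d$, and that $W(z,r)\to\Theta(u,z)$ uniformly on $K$. Let $\TT$ and $q$ be given by Proposition \ref{prop:uniform} for this $\Theta_1$.

\step{2} We show that $\mu$ spreads in $k$ directions at a definite fraction of the scales. Let $m\ge20$ be an integer, to be chosen. Let $\mathcal Q_j$ be the family of the half-open $m$-adic cubes of side $m^{-j}$, and let $Q_j(z)\in\mathcal Q_j$ be the cube containing $z$. We say that $Q\in\mathcal Q_j$ is \emph{spread} if $\mu(Q)>0$ and
$$\mu\big(\{z\in Q:\dist(z,P)>m^{-j-1}\}\big)\ge m^{-d}\mu(Q)\quad\text{for every affine $(k-1)$-plane }P.$$

By the Cauchy-Schwarz inequality, the $m^d$ children $Q'$ of any cube $Q$ satisfy
$$\sum_{Q'}\mu(Q')^{1/2}\le m^{d/2}\mu(Q)^{1/2}.$$
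If $Q$ is not spread, all of its mass except at most $m^{-d}\mu(Q)$ is carried by at most $C_dm^{k-1}$ children. In that case
$$\sum_{Q'}\mu(Q')^{1/2}\le\big((C_dm^{k-1})^{1/2}+1\big)\mu(Q)^{1/2}\le m^{s'/2}\mu(Q)^{1/2},$$
provided that $m$ is large. We fix such an $m$.

Let $N_J(z)$ be the number of indices $0\le j<J$ for which $Q_j(z)$ is spread. It is constant on each $Q\in\mathcal Q_J$. The last two inequalities show that
$$\sum_{Q\in\mathcal Q_J}\mu(Q)^{1/2}\,m^{-(s'J+dN_J(Q))/2}$$
is non-increasing in $J$, hence bounded. By \eqref{eq:frostman}, $\mu(Q)\le Cm^{-sJ/2}\mu(Q)^{1/2}$ for $Q\in\mathcal Q_J$. Setting $c:=(s-s')/(2d)$, we conclude that
\begin{equation}\label{eq:deviation}
\mu(\{N_J\le cJ\})\le Cm^{-(s-s')J/4}.
\end{equation}

\step{3} We apply Proposition \ref{prop:uniform} on spread cubes. Let $r_j:=4\sqrt d\,m^{-j}$. For $z\in K$ and large $j$, define
$$E_j(z):=W(z,r_j)-\Theta(u,z),\qquad D_j(z):=W(z,5r_j)-W(z,r_j/4).$$
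Let $\overline D_j(z)$ be the $\mu$-average of $D_j$ on $Q_j(z)$, so that $\int\overline D_j\,d\mu=\int D_j\,d\mu$. The intervals $(r_j/4,5r_j)$ are disjoint because $m\ge20$. Hence, for large $i$,
\begin{equation}\label{eq:sumD}
\sum_{j\ge i}\int(D_j+\overline D_j)\,d\mu\le2e_{i-1},\qquad\text{where }e_i:=\int E_i\,d\mu.
\end{equation}

Let $z_0\in K$ and suppose that $Q:=Q_j(z_0)$ is spread. By Chebyshev's inequality, the points of $Q$ where $D_j>2m^d\overline D_j(z_0)$ have measure at most $\frac12m^{-d}\mu(Q)$. So we can choose, one after the other, points $z_1,\dots,z_k\in Q\cap K$ such that
$$D_j(z_l)\le2m^d\overline D_j(z_0)\qquad\text{and}\qquad\dist\big(z_l,\operatorname{aff}(z_0,\dots,z_{l-1})\big)>m^{-j-1}.$$

Let $\tilde u:=u_{z_0,r_j}$ and $\zeta_l:=(z_l-z_0)/r_j$. Let $V$ be the span of $\zeta_1,\dots,\zeta_k$. These vectors have length at most $1/4$, and each has distance at least $(4\sqrt d\,m)^{-1}$ from the span of the previous ones. Setting $\tilde h_l:=(z-\zeta_l)\cdot\nabla\tilde u-\tilde u$, we have $\zeta_l\cdot\nabla\tilde u=\tilde h_0-\tilde h_l$. Therefore
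$$|\nabla_V\tilde u|^2\le C\sum_{l=0}^k\tilde h_l^2.$$
Since $B_4\setminus B_{1/2}\subset B_5(\zeta_l)\setminus B_{1/4}(\zeta_l)$, the monotonicity formula at $z_l$ bounds the integral of $\tilde h_l^2$ on this annulus by $CD_j(z_l)$. By Step 1, Proposition \ref{prop:uniform} applies to $\tilde u$ for all $j\ge j_0$, with $j_0$ independent of $z_0$. We obtain
\begin{equation}\label{eq:spread0}
\dist\big(W(z_0,r_j),\TT\big)^q\le C\big(D_j(z_0)+\overline D_j(z_0)\big).
\end{equation}

For $\mu$-almost every $z_0$, infinitely many of the cubes $Q_j(z_0)$ are spread, by \eqref{eq:deviation} and the Borel-Cantelli lemma. By \eqref{eq:sumD}, the right-hand side of \eqref{eq:spread0} tends to zero for $\mu$-almost every $z_0$. Hence $\Theta(u,z_0)\in\TT$ almost everywhere. Now $\TT$ is finite and $E_j\to0$ uniformly on $K$. So, after increasing $j_0$, the distance in \eqref{eq:spread0} equals $E_j(z_0)$. We have proved that, for $\mu$-almost every $z$,
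\begin{equation}\label{eq:spread}
E_j(z)^q\le C\big(D_j(z)+\overline D_j(z)\big)\quad\text{whenever $j\ge j_0$ and $Q_j(z)$ is spread.}
\end{equation}

\step{4} We deduce the decay of the energy. Let $J$ be large and $i:=\lfloor cJ/2\rfloor$. If $N_J(z)>cJ$, then $Q_j(z)$ is spread for at least $cJ/2$ indices $j\in[i,J)$. For each of them $E_J(z)\le E_j(z)$. Summing \eqref{eq:spread} over these indices, integrating and using \eqref{eq:sumD}, we get
$$\int_{\{N_J>cJ\}}E_J^q\,d\mu\le\frac CJ\,e_{i-1}.$$
By H\"older's inequality and \eqref{eq:deviation}, it follows that
$$e_J\le C\Big(\frac{e_{\lfloor cJ/2\rfloor-1}}{J}\Big)^{1/q}+Cm^{-(s-s')J/4}.$$

Thus $e_J=O(J^{-\beta})$ implies $e_J=O(J^{-(1+\beta)/q})$. We iterate this implication, starting from $\beta=0$. The exponents increase to $1/(q-1)\in(1,\infty]$, because $q<2$. After finitely many steps we reach $e_J=O(J^{-1-2\alpha})$ for some $\alpha>0$.

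Then $\sum_l2^{l(1+\alpha)}e_{2^l}<\infty$, and so $E_{2^l}(z)=O(2^{-l(1+\alpha)})$ for $\mu$-almost every $z$. By the monotonicity of $W$, these points satisfy \eqref{eq:decay}. This contradicts $K\subset\NN$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

A rate of convergence in $L^2(\partial B_1)$ gives a rate of the same type in $L^\infty(B_1)$. Indeed, since the functions are uniformly Lipschitz, interpolation gives
$$\|u_{z,r}-b\|_{L^\infty(\partial B_1)}\le C\|u_{z,r}-b\|_{L^2(\partial B_1)}^{2/(d+1)}.$$
Applying this at all radii smaller than $r$, and using the homogeneity of $b$, gives the bound in $B_1$.

\begin{proof}[Proof of Theorem \ref{thm:wedge}]
Let $p=\theta_0|z\cdot e|$ be the given blow-up, so that $z_0\in\Sigma^H_u$. Let $\delta$ be the constant of Proposition \ref{prop:wedge}, which we may take as small as we wish.

\step{1} We prove a decay estimate at one scale. Let $\tilde u$ satisfy the hypotheses of Proposition \ref{prop:wedge}, and set $E(r):=W(\tilde u_r)-\omega_d$. For $\tau\in(0,1)$, the proposition and \eqref{eq:mono} give
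$$E(\tau)\le E(1)\le C\Big(4^{d+2}\big(E(4)-E(\tau)\big)+\tau^{d+2}E(\tau)\Big).$$
We fix $\tau$ with $C\tau^{d+2}\le1/2$. Then $E(\tau)\le\gamma E(4)$ for some $\gamma=\gamma(d,L,\theta_0)<1$.

\step{2} We iterate. Given $\delta_1\in(0,\delta)$, there is $\bar r>0$ such that
$$\|u_{z,\bar r}-p\|_{L^2(\partial B_1)}<\delta_1\qquad\text{and}\qquad W(z,4\bar r)-\omega_d<\delta_1$$
for $z=z_0$. By continuity, the same holds for every $z$ near $z_0$. Fix such a point $z\in\Sigma^H_u$, and let $r_i:=(\tau/4)^i\bar r$. As long as $u_{z,r_i}$ satisfies \eqref{eq:wedge-hyp}, Step 1 and \eqref{eq:drift} give
$$W(z,4r_{i+1})-\omega_d\le\gamma^{i+1}\delta_1\qquad\text{and}\qquad\|u_{z,r_{i+1}}-u_{z,r_i}\|_{L^2(\partial B_1)}\le C(\gamma^i\delta_1)^{1/2}.$$
If $\delta_1$ is small, these bounds show by induction that \eqref{eq:wedge-hyp} holds for every $i$.

Hence $u_{z,r}$ converges to a limit $b_z$, with a rate $Cr^\alpha$ that is uniform in $z$. The limit is within $\delta$ of $p$ in $L^2(\partial B_1)$, so it is not zero. By Lemma \ref{lem:cones} (i), $b_z(\xi)=|a_z\cdot\xi|$ for a vector $a_z$ close to $\theta_0e$.

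\step{3} We construct the hypersurface. Let $z\ne z'$ be two such points. Set $r:=2|z-z'|$ and $\zeta:=(z'-z)/r$. Since $u_{z',r}=u_{z,r}(\zeta+\cdot)$, we have
$$\big||a_z\cdot(\zeta+\xi)|-|a_{z'}\cdot\xi|\big|\le Cr^\alpha\quad\text{for }\xi\in B_{1/2}.$$
Taking $\xi=0$ gives $|a_z\cdot(z'-z)|\le Cr^{1+\alpha}$. Taking $\xi\in B_{1/8}(e/4)$ then gives $|a_z-a_{z'}|\le Cr^\alpha$. By Whitney's extension theorem, there is a $C^{1,\alpha}$ function that vanishes on $\Sigma^H_u$ near $z_0$ and has gradient $a_z$ there. We conclude by the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $z_0\in\Sigma^H_u$. If all the blow-ups at $z_0$ vanish, we are in case (i). Otherwise one of them is a cone with energy $\omega_d$. Then Lemma \ref{lem:cones} (i) and Theorem \ref{thm:wedge} give case (ii).

Now let $z_0\in\Gamma_u\setminus\Sigma^H_u$. Every blow-up at $z_0$ is a cone with energy less than $\omega_d$. If $d=2$, the point is regular by Lemma \ref{lem:cones} (ii) and Proposition \ref{prop:kw} (iii). If $d=3$, the blow-ups have isolated singularity by Lemma \ref{lem:cones} (iii). Then \cite[Theorem 1.1]{CV} gives uniqueness with a logarithmic rate.

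If $d\ge4$, let $\NN$ be the set of Proposition \ref{prop:avg}, and suppose that $z_0\notin\NN$. Set $t_l:=\exp(-2^l)$. By \eqref{eq:drift} and \eqref{eq:decay}, for large $l$ and $r\in[t_{l+1},t_l]$,
$$\|u_{z_0,r}-u_{z_0,t_l}\|_{L^2(\partial B_1)}\le C\,2^{l/2}\,2^{-l(1+\alpha)/2}=C\,2^{-l\alpha/2}.$$
Summing in $l$, we see that $u_{z_0,r}$ converges in $L^2(\partial B_1)$ with rate $|\log r|^{-\alpha/2}$. This is case (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}]
For $i\ge2$, let $F_i$ be the compact set of the points $z\in\Gamma_u\cap\overline B_{1-1/i}$ such that
$$\|u_{z,r}-u_{z,t}\|_{L^\infty(B_1)}\le i\,|\log r|^{-1/i}\quad\text{whenever }0<t<r<1/i.$$
By Theorem \ref{thm:main}, these sets cover $\Gamma_u\setminus(\Sigma^H_u\cup\NN)$. On $F_i$ the blow-up $b_z$ is a uniform limit of continuous functions of $z$, so it is continuous in $z$.

Fix $i$ and $\ell$, and let $F:=\{z\in F_i\setminus\Sigma^H_u:\dim S(b_z)=\ell\}$. The dimension of the spine is upper semicontinuous. So $F$ is $\sigma$-compact, and $z\mapsto S(b_z)$ is continuous on $F$.

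Let $z_j\ne z_j'$ be points of $F$ converging to $z\in F$, and set $r_j:=|z_j-z_j'|$. Both $u_{z_j,r_j}$ and $u_{z_j',r_j}$ converge locally uniformly to $b_z$. Hence every limit of $(z_j'-z_j)/r_j$ belongs to $S(b_z)$. It follows that each compact subset of $F$ is locally a graph satisfying the hypotheses of Whitney's $C^1$ extension theorem, with tangent spaces $S(b_z)$. So $F$ is covered by countably many $C^1$ submanifolds of dimension $\ell$.

At singular points $\ell\le d-3$, by Lemma \ref{lem:cones} (ii) and Proposition \ref{prop:kw} (iii). The sets with $\ell\le d-4$, together with $\NN$, have dimension at most $d-4$. This concludes the proof.
\end{proof}

\end{document}
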